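\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
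\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\ch}{ch}

\title{Hilbert series beyond bounded twisted commutative algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finitely generated module over a twisted commutative algebra is an infinite sum of Schur functors, and one would like to know which sums occur. We show that if the algebra is generated in degrees at most four, then the character of the module is D-finite. In particular, its Hilbert series satisfies a linear differential equation with polynomial coefficients. This applies to the coordinate ring of every $\GL$-stable scheme of tensors of order at most four.
\end{abstract}

\maketitle

\section{Introduction}

A polynomial functor is determined by its character, which is a symmetric function. The functors that arise as coordinate rings of varieties of tensors have infinite length, so their characters are infinite series. They are, however, finitely generated modules over {\bf twisted commutative algebras} (tca's), that is, over commutative algebras in the category of polynomial functors. In ordinary commutative algebra, finite generation forces the Hilbert series to be rational. The aim of this paper is to find out what it forces here.

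Let $M$ be a finitely generated module over a finitely generated tca $A$ with $A_0=\bC$. Let $M_n$ be the $1^n$ weight space of $M(\bC^n)$, and put $\rH_M(t)=\sum \dim(M_n)t^n/n!$. When $A$ is generated in degree one, Snowden \cite{Sn1} showed that $\rH_M$ is a polynomial in $t$ and $e^t$. When the partitions in $A$ have a bounded number of rows, Sam and Snowden \cite{SS2} showed that $\rH_M$ is D-finite. Both results rest on the fact that $M$ is determined by its value on one finite dimensional space. That already fails for $A=\Sym(\Sym^2)$. The modules of finite length over this algebra govern the stable representation theory of the orthogonal groups \cite{SS1} and the orthogonal Schur functors of \cite{SS3}, whose Hilbert series are determined there. The other modules involve partitions of every shape.

Our main result removes the boundedness assumption in low degrees. Write the character $\ch M$ as a series in the power sums $p_1,p_2,\ldots$. Following Gessel \cite{Ge}, call such a series D-finite if it becomes a D-finite power series whenever all but finitely many $p_m$ are set to zero.

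\begin{theorem} \label{thm:main}
Let $A$ be a tca with $A_0=\bC$ that is finitely generated in degrees $\le 4$, and let $M$ be a finitely generated $A$-module. Then $\ch M$ is D-finite. In particular, $\rH_M(t)$ is D-finite, and so $\dim M_n$ satisfies a linear recurrence with polynomial coefficients.
\end{theorem}

By Gessel's theorem on scalar products \cite{Ge}, the dimension of the weight space $(k,\ldots,k)$ of $M(\bC^n)$ satisfies such a recurrence in $n$ as well, for each $k$. For $M=\Sym(\Sym^2)$ this is Gessel's result on $k$-regular multigraphs; the theorem says that it persists when arbitrary $\GL$-stable relations are imposed. One cannot hope for elementary functions, since skew forms of rank $\le 2$ already give the Catalan numbers.

The conclusion of Theorem~\ref{thm:main} is formally stronger than noetherianity. Indeed, if a submodule needed generators in infinitely many degrees, then subsets of these generators would give uncountably many Hilbert series, whereas there are only countably many D-finite series with rational coefficients. Any proof must therefore establish noetherianity along the way. In the literature this is available for bounded tca's \cite{Sn1} and for a few algebras of degree two, beginning with \cite{NSS}. In general one has the topological statement \cite{Dr}, and the algebraic one fails in positive characteristic \cite{Ga}. We thus carry a bound on syzygies through the whole argument, alongside the character.

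We now describe the method. By noetherian induction, we can work at the generic point of a variety of tensors and disregard torsion modules. There are then three main moves. A tensor of infinite strength can be treated as a new vector variable, which changes the character by a plethysm. Linear forms that occur in a decomposition of a tensor can be removed by pushing forward along a super Grassmannian, which changes the character by an integral operator. Both operations preserve a suitable strengthening of D-finiteness, and they suffice through degree three. In degree four one meets sums of products of quadrics, and the set of quartics of bounded strength is not closed \cite{BBOV}. The third move compares such a variety with a birational model that need not be finite over it. We do not know whether the theorem holds in degrees five and higher.

We set up the induction in \S\ref{s:char} and study generic points in \S\ref{s:gen}. Tensors of order at most three are treated in \S\ref{s:cubic}, and quartics in \S\ref{s:quartic}. In \S\ref{s:other} we return to orthogonal Schur functors and explain the obstacle in degree five.

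\section{Characters and syzygies} \label{s:char}

\subsection{First definitions}

The induction requires a larger setting than that of the theorem. Let $\cV$ be the category of polynomial functors of several variables $V=(V_1,\ldots,V_s)$, with values in complex super vector spaces, that carry finitely many additional $\mathbf{Z}$-gradings called {\bf weights}. Its objects are direct sums of products of Schur functors, with shifts of parity and weight. Some weights are {\bf designated}, and the {\bf degree} is the sum of the polynomial degree and the designated weights. The numbers of variables and of weights will change during the proof.

An {\bf algebra} is a commutative algebra in $\cV$ generated by a finite length object with non-negative weights. We write $A_0$ for its part of degree zero. Ideals and modules are taken in $\cV$.

We evaluate functors on super vector spaces. Recall that $\bS_\lambda(\bC^{a|b})\ne 0$ exactly when $\lambda_{a+1}\le b$; we then say that $\lambda$ lies in the {\bf $(a|b)$-hook}. A partition of $n$ lies in the $(a|a)$-hook if $a\ge\sqrt n$. If $\lambda$ and $\mu$ lie in the $(a|a)$- and $(b|b)$-hooks, then the constituents of $\bS_\lambda\otimes\bS_\mu$ lie in the $(a+b|a+b)$-hook. An object is {\bf bounded} if all its partitions lie in one hook.

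Let $\bV$ be a tuple of copies of $\bC^{\infty|\infty}$. Subfunctors of $F$ correspond to $\mathfrak{gl}(\bV)$-submodules of $F(\bV)$. A {\bf point} of $A$ is a homomorphism $x\colon A(\bV)\to K$ to a purely even field extension of $\bC$. It is {\bf faithful} if it kills no non-zero subfunctor, homogeneous for the weights or not. A {\bf domain} is an algebra with a faithful point. A module over a domain is {\bf torsion} if each finitely generated submodule is killed by a non-zero ideal.

\begin{theorem} \label{thm:top}
Let $A$ be an algebra.
\begin{enumerate}
\item[(a)] The zero loci of ideals in $\operatorname{Spec}A(\bV)$ satisfy the descending chain condition, and each has finitely many irreducible components.
\item[(b)] A finitely generated ideal that is killed by all points is nilpotent.
\end{enumerate}
\end{theorem}

\begin{proof}
Set all variables equal. For (a), apply Draisma's theorem \cite{Dr} to the quotient of $A(V\otimes\bC^{1|1})$ by its odd elements. For (b), apply \cite[Theorem~A]{Sn2} to the even part of $A$, which contains the square of every odd subfunctor.
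\end{proof}

\subsection{D-finite characters}

A power series in finitely many indeterminates is {\bf D-finite} if its derivatives span a finite dimensional space over the field of rational functions. By \cite{Li1,Li2}, this class is closed under sums, products, and Hadamard products in any subset of the indeterminates. It is also closed under substituting polynomials and dividing by polynomials, whenever the result is a well-defined power series. We allow a power series to be multiplied by a Laurent monomial.

Suppose $F\in\cV$ has finite length in each degree and its weights are bounded below. Its {\bf character} $\ch F$ is the sum, over its irreducible summands, of $\pm t^{\nu}s_{\lambda^1}\cdots s_{\lambda^s}$, where $\nu$ is the weight and the sign is the parity. An {\bf evaluation} $Z$ is a substitution
\[
p_m\mapsto \sum_i \xi_i^m-\sum_j\eta_j^m+u_m,
\]
where the $\xi_i$, the $\eta_j$, and $u_1,\ldots,u_k$ are finitely many indeterminates and $u_m=0$ for $m>k$. We denote it by $f\mapsto f[Z]$, and write $Z=\xi-\eta$ if $k=0$. We say that $F$ is {\bf D-finite} if $\ch F$ becomes D-finite under every choice of evaluations of the $s$ variables. Taking no $\xi$'s or $\eta$'s, we see that this implies D-finiteness in Gessel's sense. The extra indeterminates are what make the next two lemmas possible.

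\begin{lemma} \label{lem:pleth}
If $F$ is D-finite, so is the functor obtained by substituting $\bS_\lambda(V_1)$, with $\lambda\ne\emptyset$, for another variable.
\end{lemma}

\begin{proof}
Under an evaluation of $V_1$, the plethysm $p_m\circ s_\lambda$ becomes $\sum X_i^m-\sum Y_j^m+U_m$. Here the $X_i$ and $Y_j$ are the monomials of $s_\lambda[\xi-\eta]$, and $U_m$ is a polynomial without constant term that vanishes for $m>k$. So we are substituting polynomials into an evaluation of $\ch F$.
\end{proof}

\begin{lemma} \label{lem:lift}
Let $e=(e_1,\ldots,e_r)$ and $e'=(e'_1,\ldots,e'_s)$. For $\alpha$ in the $(r|s)$-hook, let $g_\alpha$ be a power series in some other indeterminates. If $\sum s_\alpha[e-e']g_\alpha$ is D-finite, then so is $\sum s_\alpha[Z]g_\alpha$ for every evaluation $Z$.
\end{lemma}

\begin{proof}
We use induction on $\min(r,s)$. Call $\alpha$ large if it contains the $r\times s$ rectangle. If $rs>0$, the other partitions are those in the $(r-1|s-1)$-hook, and putting $e_r=e'_s=0$ isolates their terms. By induction, their contribution is D-finite for every $Z$, including $Z=e-e'$. Thus the sum of $s_\alpha[e-e']g_\alpha$ over large $\alpha$ is D-finite.

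A large $\alpha$ is the rectangle with a partition $\mu$ attached to its right and the transpose of a partition $\nu$ attached below. The factorization formula of \cite{BR} reads
\[
s_\alpha[e-e']=(-1)^{|\nu|}s_\mu(e)s_\nu(e')\prod_{i,j}(e_i-e'_j).
\]
Divide by the product, and multiply by the Vandermonde determinants of $e$ and $e'$. We find that $\sum_{\text{large}}b_\alpha g_\alpha$ is D-finite, where each $b_\alpha$ is a product of two alternants. It has $r!s!$ monomials, with coefficients $\pm1$, and no two $b_\alpha$ share a monomial.

The Cauchy series $\sum s_\alpha[e-e']s_\alpha[Z]$ is a rational function times the exponential of a polynomial. Hence the same argument shows that $\sum_{\text{large}}b_\alpha s_\alpha[Z]$ is D-finite. Take the Hadamard product of the two series in $(e,e')$, and put $e=e'=1$. The result is $r!s!\sum_{\text{large}}s_\alpha[Z]g_\alpha$.
\end{proof}

\subsection{Good modules}

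A sequence of objects $X_p$ is {\bf subquadratic} if $X_p$ lies in degrees $\le\tau_p$, with $\tau_p$ finite and $\tau_p=o(p^2)$. Let $P$ be a finite length object of positive degrees that generates $A$ over $A_0$. We write $\Kos(P;M)$ for the Koszul complex $\bigwedge^\bullet(P)\otimes M$ and $\rH_p(P;M)$ for its homology. A finitely generated module is {\bf slow} if $\rH_\bullet(P;M)$ is subquadratic. This does not depend on $P$, since adjoining redundant generators $P'$ tensors the homology with $\bigwedge^\bullet(P')$. It is a quantitative form of the property (FT) of \cite{NSS}. A surjection from a finitely generated module to a slow one has finitely generated kernel.

A finitely generated module is {\bf good} if it is slow and, in case it has finite length in each degree, D-finite. An algebra is {\bf good} if all its finitely generated modules are. Good algebras are noetherian. We will prove:

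\begin{theorem} \label{thm:good}
An algebra in one variable that is generated in degrees $\le4$ is good.
\end{theorem}

This contains Theorem~\ref{thm:main}. Given a class $\cC$ of algebras containing $\bC$, we say that $A$ is {\bf $\cC$-good} if $A\otimes C$ is good for all $C\in\cC$.

\begin{lemma} \label{lem:dev}
To prove that $A$ is $\cC$-good, it suffices to prove this for each quotient domain of $A$ whose proper quotients are $\cC$-good.
\end{lemma}

\begin{proof}
Suppose $A/I$ is not $\cC$-good, with the zero locus of $I$ minimal. Let $x_i$ be the generic points of this locus, and let $\fq_i$ be the largest subfunctor killed by $x_i$. It is homogeneous, as the components are stable under the torus defined by the weights. Proper quotients of the domain $A/\fq_i$ have smaller zero loci, so $A/\fq_i$ is $\cC$-good. In particular, $\fq_i$ is finitely generated. Thus $\prod\fq_i$ is nilpotent modulo $I$, and every finitely generated $A/I\otimes C$-module has a finite filtration with good quotients. This is a contradiction.
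\end{proof}

Call a domain {\bf prepared} if its proper quotients are good. If a domain has $A_0\ne\bC$, then its modules of finite length in each degree are torsion. So for a prepared domain we need only consider characters when $A_0=\bC$.

\begin{lemma} \label{lem:compare}
Let $A$ be a prepared domain, let $M$ be finitely generated, and let $M\to X$ be a map of complexes whose cone has torsion cohomology. Assume:
\begin{enumerate}
\item[(a)] $\rH^j(X)=0$ for $j<0$, and $\bigoplus_j\rH^j(X)$ is bounded below in degree and finitely generated over $A_0$ in each degree;
\item[(b)] $\rH_p(P;X)$ vanishes for $p\ll0$ and is subquadratic.
\end{enumerate}
Then $M$ is slow. If $A_0=\bC$ and $\sum(-1)^j\ch\rH^j(X)$ is D-finite, then $M$ is good.
\end{lemma}

\begin{proof}
Say $\rH_p(P;X)=0$ for $p<-c$. A class of least degree in $\bigoplus_{j>c}\rH^j(X)$ would survive in Koszul homology, so this sum vanishes. Then $\rH^c(X)/P\rH^c(X)=\rH_{-c}(P;X)$, and so $\rH^c(X)$ is finitely generated. If $c>0$ it is torsion, hence good, and we can truncate $X$. Repeating this, we find that $\rH^0(X)$ is finitely generated and slow. The cokernel of $M\to\rH^0(X)$ is good. Thus the image is slow, and the kernel is finitely generated and good. The result follows.
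\end{proof}

\section{Generic structure} \label{s:gen}

In this section $A$ is a domain with faithful point $x$. We let $\Lambda$ be the local ring of $A(\bV)$ at $x$, and write $M_\Lambda$ and $M_x$ for the localization and fiber of $M(\bV)$. Weights play no role unless we mention them, and the ground field can be any extension of $\bC$. We order finite length functors by comparing their numbers of irreducible summands in each polynomial degree, starting from the top. There are no infinite descending chains.

\subsection{The shift theorem}

For a finite dimensional $U\subset\bV$, let $M^U$ be the functor $V\mapsto M(U\oplus V)$, with the even elements of $A(U)$ that are non-zero at $x$ inverted. The next result is the super version of the shift theorem of \cite{Sn3}, whose proof goes back to \cite{Dr,BDES}.

\begin{proposition} \label{prop:shift}
The map $A(\bV)\to\Lambda$ is injective. If $M$ is finitely generated, then for all large $U$ we have $M^U\cong A^U\otimes F$ with $F$ of finite length.
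\end{proposition}

\begin{proof}
Suppose $\sum a_im_i=0$, where the $m_i\in M(\bV)$ are independent in $M_x$. By the Leibniz rule and induction on the order of $D\in\mathrm{U}(\mathfrak{gl}(\bV))$, we have $x(Da_i)=0$ for all $D$. Thus $a_i=0$. Taking $M=A$ gives the first claim.

Now suppose given a surjection $A^U\otimes(F'\oplus F'')\to M^U$ such that the $F''$-coefficients of all relations vanish at $x$; initially $F''=0$. We use induction on $F'$. If $F'=0$, there are no relations, by the previous paragraph. Otherwise let $F'_d$ be the part of $F'$ of top degree. We may assume that some relation, defined on a finite dimensional space $U_1$, has an $F'_d$-coefficient that is non-zero at $x$, since if not we move $F'_d$ into $F''$.

Apply the maps $1+\gamma\colon U_1\to U_1\oplus V$ to this relation, and take the part of degree $d$ in $V$. By Schur's lemma, we obtain an irreducible space of relations in which some irreducible summand of $F'_d(V)$ has as its coefficient an element of $A^U(U_1)$ that is non-zero at $x$. After replacing $U$ by $U\oplus U_1$, this summand is redundant. Replace $F''$ by $F''(U_1\oplus V)$, and $F'$ by $F'(U_1\oplus V)$ with that summand removed. The hypothesis is preserved and $F'$ has decreased. Finally, freeness persists when $U$ is enlarged.
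\end{proof}

It follows that $M_\Lambda$ is flat for every module $M$, so $M\mapsto M_x$ is exact. Moreover, $M_x=0$ if and only if $M$ is torsion. Indeed, if $M^U=0$ then one element of $A(U)$ kills generators of $M$ written in variables disjoint from $U$, and so the ideal it generates kills $M$.

The {\bf order} of $M$ is the polynomial degree of $F$. Note that $F\otimes K$ is the fiber of $M^U$ at the point that equals $x$ on $U$ and vanishes in positive degree in $V$; it is exact in $M$ for $U$ large. We say that $M$ has {\bf finite rank} if its order is $\le0$, or equivalently, if $M_x$ is finite dimensional.

\subsection{Reduction to finite rank}

For $d=(d_1,\ldots,d_s)$, let $\Phi_d(M)(V)$ be the part of
\[
M(V\oplus\bC^d)\otimes_{A(V\oplus\bC^d)}A(V)
\]
that is multilinear in the basis of $\bC^d$. The functor $\Phi_d$ is left adjoint to $V^{\otimes d}\otimes-$, with unit given by polarization, and it preserves finite generation.

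\begin{lemma} \label{lem:top}
If $M$ has finite rank, then $\Phi_d(M)$ is torsion for $d\ne0$. If $M$ has order $m>0$, then $\Phi_d(M)$ has finite rank for $|d|=m$, and the cokernel of
\[
M\to\bigoplus_{|d|=m}(V^{\otimes d}\otimes\Phi_d(M))^{S_d}
\]
has order $<m$. So does the kernel, if it is finitely generated.
\end{lemma}

\begin{proof}
If $M^U=A^U\otimes F$, then $\Phi_d(M)^U$ is free on the multilinear part of $F(V\oplus\bC^d)$. On the degree $m$ part of $F\otimes K$, the displayed map is the isomorphism of Schur--Weyl duality.
\end{proof}

\begin{corollary} \label{cor:finrank}
A prepared domain is good if its finitely generated modules of finite rank are good.
\end{corollary}

\begin{proof}
We use induction on the order. The target of the above map is a sum of finite rank modules tensored with Schur functors, so it is good. The cokernel is good by induction. Hence the image is good, and the kernel is finitely generated and thus good.
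\end{proof}

A {\bf polynomial algebra} is one of the form $T=K\otimes\Sym(W)$, where $W$ has finite length and no constant term. We only consider its $K$-linear points $w\colon T(\bV)\to K$. Maps to $T$ ignore weights. Such a map gives a weight-preserving map to the Laurent polynomial ring $\wt T=T[t^{\pm1}]$, by multiplying elements of weight $\nu$ by $t^\nu$.

Suppose $A\subset T$ and $x$ is induced by a faithful point $w$. Define $T(U\oplus V)\to T(V)$ to be $w$ on $W(U)$, the identity on $W(V)$, and zero on the mixed coordinates. Base change of $M^U$ along this map yields an $A$-linear map
\begin{equation} \label{eq:theta}
\theta\colon M\to T\otimes F.
\end{equation}
This is the construction behind the embedding theorem of \cite{Sn3}.

If $M$ has finite rank, then $M^U$ is extended from $M(U)$, and $\theta\colon M\to T\otimes_K M_x$ is natural in $M$. In this case $w\circ\theta$ is the map $M(\bV)\to M_x$ followed by an automorphism. To see this, note that the fiber of $M(U\oplus\bV)$ at $w|_U\oplus w$ is identified with $M_x$ by either copy of $U$. In particular, the kernel of $\theta$ is the torsion submodule.

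\subsection{Parametrizations}

Let $w$ be a point of $T=K\otimes\Sym(W)$. An irreducible subfunctor $S\subset K\otimes W$ is {\bf weak} if $w|_S$ factors as $S\to(T'_+)^2\to K$ for some point of some polynomial algebra $T'$. This is the usual notion of finite strength. The following lemma is the super version of the main result of \cite{BDE}.

\begin{lemma} \label{lem:strength}
If no subfunctor is weak, then $w$ is faithful. If $S$ is weak, then $w|_S$ kills a non-zero ideal of $\Sym(S)$ defined over $\bC$.
\end{lemma}

\begin{proof}
Suppose $w$ kills a non-zero subfunctor. Among the non-zero elements of such subfunctors, choose $a$ of least degree as a polynomial, and let $d$ be minimal with $a\in\Sym(W_{\le d})$. The partial derivatives along $W_d$ of the subfunctor generated by $a$ span a non-zero subfunctor of smaller degree. So we may assume that $a\in T(U)$ and that one of these derivatives of $a$ is non-zero at $w$.

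For $\gamma\colon U\to V$, take the part of $(1+\gamma)a$ of degree $d$ in $V$, and specialize $T(U)$ by $w$. These elements generate a subfunctor of $W_d\oplus(T'_+)^2$, where $T'$ is generated by the coordinates on $U\oplus V$ of degree $1,\ldots,d-1$ in $V$. It has non-zero projection to $W_d$, and is killed by the pullback of $w$ along $U\oplus\bV\to\bV$. Thus $W_d$ has a weak subfunctor.

If $S$ is weak of degree $d$, then $\Sym(S)$ maps to a finitely generated $\bC$-algebra generated in degrees $<d$. On $\bC^{n|n}$ the source has Krull dimension of order $n^d$ and the target $O(n^{d-1})$. So the kernel is non-zero.
\end{proof}

Now let $w$ be faithful, and let $T(U)_w$ be the local ring of $T(U)$ at $w$. A subfunctor $G\subset T$ is {\bf algebraic} over a subalgebra $R$ if $G(\bV)\subset T(U)_w\cdot R(\bV)$ for some finite dimensional $U$. This notion is transitive.

\begin{lemma} \label{lem:alg}
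Let $A\subset T$ be a domain, and let $G$ be of finite length and algebraic over $A$. For any map $\omega\colon V^{\otimes d}\to G^{\oplus r}$, the image $\cR$ of $V^{\otimes d}\otimes A\to\wt T^{\oplus r}$ has finite rank, and $w\circ\omega$ factors through $\cR_x$.
\end{lemma}

\begin{proof}
Since $G$ has finite length, finitely many elements of $T(U)_w[t^{\pm1}]$ suffice to express all of $G(\bV)$. So the free module $\cR_\Lambda$ embeds in a $\Lambda$-module with finitely many generators, say $n$. If it had infinite rank, we would get an injection $\Lambda^{n+1}\to\Lambda^n$. This is impossible, as one sees by restricting to the noetherian ring generated by the matrix entries. The last claim is clear.
\end{proof}

\begin{lemma} \label{lem:deriv}
Let $R\subset T$ be a $K$-subalgebra, and let $\Omega'\subset\Omega_{T/R}$ be the submodule generated by $dW_e$. If $\Omega'$ has order $e$, then some $R$-algebra endomorphism of $T$ kills an irreducible subfunctor of $K\otimes W_e$. If $\Omega'$ has finite rank and $e$ is the least degree in $W$, then $W_e$ is algebraic over $R$.
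\end{lemma}

\begin{proof}
Write $\Omega_{T/R}^U=T^U\otimes F$. In the first case, some irreducible $S\subset K\otimes W_e$ maps injectively to $F$. Composing \eqref{eq:theta} with a retraction gives an $R$-linear derivation $\partial\colon T\to T\otimes S'$, where $S'$ is a copy of $S$ and $\partial s=s'$ for $s\in S$. Extend it to $T\otimes\Sym(S')$ by $\partial S'=0$. It is locally nilpotent, and $\exp(\partial)$ followed by $s'\mapsto-s$ is the required endomorphism.

In the second case, $(\Omega')^U$ is generated in degree zero. So each coordinate in $W_e(U\oplus V)$ of positive degree in $V$ lies in $T(U)_w\cdot R(U\oplus V)+(T^U_+)^2$. If $e=1$, we are done for degree reasons. If $W=W_e$, we conclude by induction on the degree in $V$. These are the only two cases in which we assert or use the second statement.
\end{proof}

\begin{proposition} \label{prop:param}
Let $v$ be a point of $K\otimes\Sym(P)$, and let $P'\subset K\otimes P$ be a sum of weak subfunctors. There is a map $\varphi\colon K\otimes\Sym(P)\to T=K\otimes\Sym(W)$ and a point $w$ with $w\varphi=v$ such that:
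\begin{enumerate}
\item[(a)] $\varphi(P')\subset T_+^2$, and $W$ has no weak subfunctor;
\item[(b)] $W_1$ is algebraic over the image of $\varphi$;
\item[(c)] $\deg W\le\deg P$, strictly so if $P'$ contains the top degree part of $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the definition of weak, there are triples $(T,\varphi,w)$ with $w\varphi=v$ that satisfy (c) and $\varphi(P')\subset T_+^2$. Choose one with $W$ minimal. A weak subfunctor could be replaced by generators of lower degree, so (a) holds and $w$ is faithful. If (b) failed, Lemma~\ref{lem:deriv} would give an endomorphism $\psi$ with $\psi\varphi=\varphi$ that kills a summand $S$. Then $T/(S)$, with the point $w\psi$, would be a smaller triple.
\end{proof}

\section{Tensors of order at most three} \label{s:cubic}

\subsection{Turning a generic tensor into a variable}

Let $\sigma$ be the operation of substituting non-constant Schur functors of $V_1$ for some of the other variables. It is a faithful exact tensor functor, and it takes good modules to good modules by Lemma~\ref{lem:pleth}.

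\begin{proposition} \label{prop:subst}
Let $D$ be a good algebra and let $A$ be a prepared quotient domain of $\sigma D$. Suppose there is a map $D\to T$ to a polynomial algebra such that $x$ is induced by a faithful point $w$ of $\sigma T$. Then $A$ is good.
\end{proposition}

\begin{proof}
Replacing $D$ by its image in $T$, we have $A=\sigma D$. We can regard $w$ as a faithful point of $T$. By Corollary~\ref{cor:finrank} and Lemma~\ref{lem:compare}, it suffices to treat a torsion-free $A$-module $M$ of finite rank.

By \eqref{eq:theta}, $M$ embeds in $\sigma\wt T^{\oplus r}$, and hence in $\sigma N$ for a finitely generated torsion-free $D$-module $N$. Choose $N$ of least order $m$, and suppose $m>0$. For $|d|=m$, the module $\Phi_d(N)$ embeds in a sum of copies of $T$, modulo torsion. Every map from $M$ to $\sigma(V^{\otimes d})\otimes\sigma T$ vanishes, by adjunction and the first part of Lemma~\ref{lem:top}. So we can replace $N$ by the kernel of its map to $\bigoplus V^{\otimes d}\otimes(\Phi_d(N)/\text{torsion})$, which has smaller order. Thus $N$ has finite rank.

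Put $M''=\sigma N/M$, and let $N'$ be the kernel of the $D$-linear map
\[
N\xrightarrow{\ \theta\ }T\otimes N_x\to T\otimes M''_x.
\]
If we shift $N$ by the spaces $\bS_\lambda(U)$ in the substituted variables, then $\sigma\theta_N=\theta_{\sigma N}$. By naturality of $\theta$, the module $\sigma N'$ is the preimage of the torsion of $M''$. In particular, $N'$ is homogeneous for the weights. Thus $M$ has torsion cokernel in the good module $\sigma N'$, and so it is good.
\end{proof}

\subsection{Removing linear forms}

We now adapt the geometric technique of Kempf, Lascoux, and Weyman \cite{We} to super Grassmannians. Let $E=(E_i)$ be finite dimensional, and write $V=E\oplus Q$. Let $\fp\subset\mathfrak{gl}(V)$ be the stabilizer of $Q$. Let $\Sh_E A$ be $A(E\oplus Q)$, regarded as an algebra in the variables $Q$, with a new designated weight for each basis vector of $E$.

\begin{proposition} \label{prop:kempf}
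Let $A$ be a prepared domain, and let $\cR_i$ be a finite rank quotient of $V_i\otimes A$ for each $i$. Choose coordinates over $K$ so that $\bV=E\oplus Q$, where $Q_i$ is the kernel of $\bV_i\to(\cR_i)_x$. Suppose $x$ kills a $\fp$-stable ideal $\fb$ such that $\Sh_E(A)/\fb$ is good. Then $A$ is good.
\end{proposition}

Let $\cP$ be the category of polynomial representations of the monoid of endomorphisms of $V$ that preserve $Q$. Let $\Gamma\colon\cP\to\cV$ be the right adjoint of restriction. We regard $E=V/Q$ as an object of $\cP$.

\begin{lemma} \label{lem:bott}
We have the following:
\begin{enumerate}
\item[(a)] The indecomposable injectives of $\cP$ are the non-zero objects $\bS_\alpha(E)\otimes\bS_\beta(V)$, up to shifts, and $\Gamma$ takes them to $\bS_\alpha(V)\otimes\bS_\beta(V)$.
\item[(b)] $\rR\Gamma$ commutes with tensoring by objects of $\cV$.
\item[(c)] There is a constant $c$ such that $\rR^j\Gamma$ vanishes in polynomial degree $n$ for $j>c(1+\sqrt n)$.
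\item[(d)] If $N\in\cP$ is D-finite as a functor of $Q$, then $\sum(-1)^j\ch\rR^j\Gamma(N)$ is D-finite.
\end{enumerate}
\end{lemma}

\begin{proof}
We can work one variable at a time. The regular representation of the monoid is $\Sym(E\otimes E^*)\otimes\Sym(V\otimes Q^*)$, and $\Gamma$ takes it to $\Sym(V\otimes E^*)\otimes\Sym(V\otimes Q^*)$. The Cauchy decomposition gives (a), and (b) follows.

Simple objects of $\cP$ are summands of the $E^{\otimes a}\otimes Q^{\otimes b}$. Using the left resolution $Q\to V$ of $E$, we reduce (c) to the objects $\bigwedge^n(Q\otimes V')$, where $V'$ is an auxiliary space. These have injective resolutions with terms $\bigwedge^{n-j}(V\otimes V')\otimes\Sym^j(E\otimes V')$. By (a), we obtain
\[
\rR^j\Gamma\big({\textstyle\bigwedge^n}(Q\otimes V')\big)=\Tor^S_{n-j}(S/I_{a\times b},\bC)_n,
\]
where $S=\Sym(V\otimes V')$, the space $E$ has dimension $(a-1|b-1)$, and $I_{a\times b}$ is the ideal of the $a\times b$ rectangle. By \cite[Theorem~3.1]{RW}, the minimal resolution of $I_{a\times b}$ consists of linear strands indexed by $q\ge0$. These begin in internal degree $(a+q)(b+q)$ and homological degree at least $q^2+2q$. A non-zero group thus has $j\le ab+(a+b)q$ with $q^2\le n$, which proves (c).

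For (d), substitute $Q=V-E$ in $\ch N$. This gives a D-finite series $\sum s_\alpha[e-e']g_\alpha[V]$, which expresses the class of $N$ in terms of injectives. By (a), the Euler characteristic is $\sum s_\alpha[V]g_\alpha[V]$. Now apply Lemma~\ref{lem:lift}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kempf}]
The map $E\otimes\Lambda\to\cR_\Lambda$ is an isomorphism. Let $y_i\in\Lambda$ be the matrix entries of the resulting map $Q\to E\otimes\Lambda$. They vanish at $x$, have weight zero, and generate a $\fp$-stable ideal. Let $J$ be its intersection with $A(\bV)$, and put $\ol A=A/J$, an algebra in $\cP$. The basis $\partial_i$ of $\Hom(Q,E)$, which is a complement to $\fp$, satisfies $\partial_iy_j=\delta_{ij}$ after adjusting signs.

For $m\in M(\bV)$, the Taylor series $\sum_\alpha(-y)^\alpha\partial^\alpha m/\alpha!$, taken with the usual signs, is a finite sum in $M_\Lambda$. It is killed by all $\partial_i$ and is congruent to $m$ modulo $J$. Write it as $m'/h$, with $m'\in M(\bV)$ and $x(h)\ne0$. Then $\partial^\alpha m'\equiv(\partial^\alpha h)m$ modulo $JM_\Lambda$. By the Poincar\'e--Birkhoff--Witt theorem, we conclude:
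\begin{itemize}
\item[($*$)] In $M_\Lambda/JM_\Lambda$, the image of the $A$-submodule generated by $m'$ contains $hm$, and lies in the image of the $\fp$-stable submodule generated by $m$.
\end{itemize}

Apply this with $M=A$. We see that a $\fp$-stable ideal killed by $x$ lies in $J$. Thus $\fb\subset J$, and $\ol A$ is good as an algebra in $Q$. We also see that a $\fp$-stable ideal of $\ol A$ not killed by $x$ contains the image of a non-zero ideal of $A$. It follows that a finitely generated $\ol A$-module $N$ in $\cP$ with $N_\Lambda=0$ is killed by a non-zero ideal of $A$. Indeed, let $h$ kill generators of $N$, with $x(h)\ne0$. Every element of $N$ is then killed by a power of $h$. A single power kills $\mathfrak{gl}(Q)$-generators written in variables of $Q$ not occurring in $h$, and hence kills $N$.

We claim that for each $\ol A$-module $N$ in $\cP$ the map $\Gamma(N)_\Lambda/J\to N_\Lambda$ is bijective. By Lemma~\ref{lem:bott}(a), $N$ is a quotient of a submodule $N'$ of some $\ol A\otimes F$ with $F\in\cV$. As $\ol A\otimes F$ embeds in its localization, ($*$) for $M=A\otimes F$ gives surjectivity for $N'$, and hence for $N$. Next, let $m\in\Gamma(N)$ map to zero in $N_\Lambda$. By ($*$), the submodule $M'$ generated by $m'$ has image in $N$ with zero localization. So $\fa M'$ maps to zero in $N$ for some $\fa\ne0$, and $\fa M'=0$ by adjunction. Thus $m=0$ in $\Gamma(N)_\Lambda/J$, which proves the claim.

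The functor $M\mapsto M_\Lambda/J$ is exact and vanishes only on torsion modules. By the claim, $\Gamma$ is therefore exact modulo torsion, and the cone of $M\to X=\rR\Gamma(M/JM)$ has torsion cohomology. Here we use injective $\ol A$-modules, which are injective in $\cP$.

Let $M$ be finitely generated. By Lemma~\ref{lem:bott}(b), there is a spectral sequence
\[
\rR^j\Gamma(\rH_i(P;M/JM))\Longrightarrow\rH_{i-j}(P;X),
\]
finite in each degree. Since $M/JM$ is slow, Lemma~\ref{lem:bott}(c) shows that the non-zero terms have $j=o(i)$. So $\rH_p(P;X)$ vanishes for $p\ll0$, and involves only $i\le2|p|+O(1)$. Lemmas~\ref{lem:compare} and~\ref{lem:bott}(d) now show that $M$ is good.
\end{proof}

\subsection{Algebras that are bounded in cubics}

From now on $V$ denotes the first variable. Let $\cK_e$ be the class of quotients of algebras $\sigma D$, where $D$ is bounded and $\sigma$ substitutes $\bS_\lambda(V)$ for a variable $V_\lambda$ for each $\lambda$ with $2\le|\lambda|\le e$. Other variables are allowed. This class is closed under tensor products and shifts, and it contains the algebras in $V$ generated in polynomial degrees $\le e$. Put $\cK=\cK_3$.

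\begin{theorem} \label{thm:K}
Every algebra in $\cK$ is good.
\end{theorem}

We first describe the points of a bounded algebra $D$. Generate $D$ by finitely many tensor products of the variables. Singling out one tensor factor gives a map $\beta\colon V_i\otimes H_i\to D$. The {\bf frames} of a point $x$ are the linear combinations of the functionals $x\beta(-,h)$ on $\bV_i$; they form a super vector space $F_i$. If $F_i$ has dimension $(a|b)$, then $x$ is non-zero on the image of $\bS_\mu(V_i)\otimes\bS_\mu(H_i)$ exactly when $\mu$ lies in the $(a|b)$-hook. So $\dim F_i$ is bounded independently of $x$.

The point $x$ factors through the quotients $F_i^*$ of $K\otimes\bV_i$. It is thus induced by a map
\[
D\to T_x=K\otimes\Sym\big({\textstyle\bigoplus}V_i\otimes F_i\big)
\]
and the tautological point of $T_x$. In $T_x$ we have $\beta(v,h)=\sum c_j(h)g_j(v)$, where the $g_j$ are a basis of $F_i$ and the matrix $(c_j(h))$ has full rank at this point. Consequently, in any parametrization of $\sigma T_x$ as in Proposition~\ref{prop:param}, the frames are algebraic over the image of $\sigma D$.

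\begin{proof}[Proof of Theorem~\ref{thm:K}]
By Lemma~\ref{lem:dev}, we may assume at each stage that $A$ is a prepared domain.

Suppose first that $A$ is bounded. The tautological point of $T_x$ is faithful, so Lemma~\ref{lem:alg} provides quotients $\cR_i$ such that the frames vanish on $Q_i$. Let $\fb$ be generated by the $\beta(Q_i\otimes H_i)$. Then $\Sh_E(A)/\fb$ does not depend on $Q$: it is a finitely generated graded supercommutative ring. Its finitely generated modules have finite filtrations by modules over an ordinary polynomial ring. So their Koszul homology has linearly bounded degrees and their characters are rational. Proposition~\ref{prop:kempf} applies.

Now let $A\in\cK_e$ with $e=2$ or $3$. We use induction on $e$, and then on the maximum $r$ of $\sum_{|\lambda|=e}\dim F_\lambda$ over the points of $A$.

If no non-zero homogeneous frame of degree $e$ is weak at $x$, apply Proposition~\ref{prop:param} to the other frames. Together with the frames of degree $e$, the resulting point is faithful, by Lemma~\ref{lem:strength}. Now apply Proposition~\ref{prop:subst} to the algebra in $\cK_{e-1}$ obtained from $D$ by making only the substitutions of degree $<e$.

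Otherwise let $g$ be a weak frame of degree $e$. Apply Proposition~\ref{prop:param} to all the frames, with $P'$ given by $g$. The linear generators of $T$ are algebraic over $A$, so Lemma~\ref{lem:alg} gives quotients $\cR_i$ such that they vanish on $Q$. Since $e\le3$, every monomial of degree $e$ in $T_+^2$ involves a linear generator, so $g$ vanishes on $Q$. Let $(a_\lambda|b_\lambda)$ be the dimension of the restriction of $F_\lambda$ to $\bS_\lambda(Q)$, for $|\lambda|=e$. Let $\fb$ be generated by the images of $\bS_\mu(\bS_\lambda(Q))\otimes\bS_\mu(H_\lambda)$ for $\mu$ outside the $(a_\lambda|b_\lambda)$-hook. This ideal is $\fp$-stable and killed by $x$. The algebra $\Sh_E(A)/\fb$ lies in $\cK_e$ and has smaller $r$. So Proposition~\ref{prop:kempf} applies.
\end{proof}

\section{Quartics} \label{s:quartic}

\subsection{Quartics built from quadrics}

Let $Y$ be a finite sum of copies of $V^{\otimes4}$, of either parity, placed in degree four. A quotient $A$ of $\Sym(Y)$ is {\bf quadratic} if it embeds in a polynomial algebra that is generated in degree two and has a faithful point. The goal of this subsection and the next is:

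\begin{proposition} \label{prop:quad}
If $A$ is quadratic and its proper quotients are $\cK$-good, then $A$ is $\cK$-good.
\end{proposition}

We begin by constructing the birational model.

\begin{lemma} \label{lem:model}
A quadratic algebra $A$ is contained in an algebra $B\in\cK$, generated by $Y'=Y^{\oplus3}$, such that $\ol B=B/YB$ is bounded and $\fa Y'\subset A$ for some non-zero ideal $\fa$ of $A$.
\end{lemma}

\begin{proof}
Choose $A\subset T=K\otimes\Sym(W)$ with $W$ of degree two and minimal, and let $\Omega=\Omega_{T/KA}$. By Lemma~\ref{lem:deriv} and minimality, $\Omega$ does not have order two. If it had order one, then Lemma~\ref{lem:top} and \eqref{eq:theta} would give a non-zero map $\Omega\to V\otimes T$. This is impossible, since the source lies in even degrees and the target in odd degrees. So $W$ is algebraic over $A$, by Lemma~\ref{lem:deriv}.

Let $L=\Hom(V^{\otimes2},T)$, a super vector space. Then $\Hom(V^{\otimes4},T)=\bigoplus_\pi L\otimes L$, where $\pi$ runs over the three pairings of the four tensor factors. So each generator $f\colon V^{\otimes4}\to A$ is a sum $\sum_\pi f_\pi$. Let $B\subset\wt T$ be generated by the $f_\pi$, each with the weight of $f$. It belongs to $\cK_2$, since the $f_\pi$ are bilinear in $V^{\otimes2}$ and factor through $L$.

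Let $\cR$ be the finite rank quotient of $V^{\otimes2}\otimes A$ attached by Lemma~\ref{lem:alg} to a basis of $L$. By the description of $w\circ\theta$, the space $\cR_x^*$ is contained in $w\circ L$. As $w$ is faithful, the map $\bigoplus_\pi\cR_x^*\otimes\cR_x^*\to(\bV^{\otimes4})^*$ is injective. Thus the cokernel of $V^{\otimes4}\otimes A\to\bigoplus_\pi\cR\otimes_A\cR$ is killed by some $\fa\ne0$. The $f_\pi$ define a map from this direct sum to $\wt T$ that takes the image of $V^{\otimes4}\otimes A$ into $A$. Hence $\fa Y'\subset A$.

At each point of $B$, the tensor $f_\pi$ has rank at most $r=\dim L$ as a bilinear form for the pairing $\pi$. Write $f_{12|34}=\sum_{i\le r}a_i\otimes b_i$ with the $b_i$ independent. Each $a_i$ is a combination of at most $r$ forms $f_{12|34}(-,-,v,v')$. At a point of $\ol B$ we have $f_{12|34}=-f_{13|24}-f_{14|23}$, so these forms have rank at most $2r$. By symmetry, every point of $\ol B$ factors through a quotient of $\bV$ of bounded dimension. It thus kills the ideal of $\Sym(Y')$ spanned by the partitions outside a fixed hook. This ideal is finitely generated by Theorem~\ref{thm:K}, and so is nilpotent in $\ol B$ by Theorem~\ref{thm:top}. Therefore $\ol B$ is bounded.
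\end{proof}

Let $\Delta=\Kos(Y;B)$, a dg algebra with $\rH_0(\Delta)=\ol B$. The next argument is modeled on Quillen's filtration by powers of an augmentation ideal \cite{Qu}.

\begin{lemma} \label{lem:hook}
Let $X$ be a dg $\Delta$-module in non-negative homological degrees, bounded below in degree, with $\rH_\bullet(Y';X)$ subquadratic. Then $\rH_p(X)$ lies in an $(a|a)$-hook with $a=o(p)$.
\end{lemma}

\begin{proof}
All tensor products are derived. Note that if $G_\bullet$ is subquadratic and $G_0=0$, then its tensor algebra is subquadratic, since $\deg G_p\le\epsilon p^2+c_\epsilon p$ for each $\epsilon>0$.

Write $X'=\bC\otimes_{\Sym(Y')}X$. Then $\bC\otimes_\Delta X=\bC\otimes_{\Delta'}X'$. The homology of $\Delta'$ is subquadratic, as $B$ is good, and $\rH_0(\Delta')=\bC$. By the bar resolution, $\bC\otimes_\Delta X$ has subquadratic homology. The same holds for $I=\ker(\Delta\to\ol B)$ in place of $X$, and $\rH_0(I)=0$.

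Let $X_j=I^{\otimes j}\otimes_\Delta X$. Then $X_{p+1}$ has no homology in homological degrees $\le p$, and the cone of $X_{j+1}\to X_j$ is $\ol B\otimes_\Delta X_j$. This cone is quasi-isomorphic to a complex of free $\ol B$-modules generated by $\rH(\bC\otimes_\Delta I)^{\otimes j}\otimes\rH(\bC\otimes_\Delta X)$. So each constituent of $\rH_p(X)$ occurs in $\ol B\otimes G$ for some $G$ of degree $o(p^2)$. The result follows.
\end{proof}

\subsection{Comparison with the model}

\begin{proof}[Proof of Proposition~\ref{prop:quad}]
Let $C\in\cK$, let $M$ be a finitely generated $A\otimes C$-module, and put $N=M\otimes_AB$. This is a good $B\otimes C$-module. Let $M_0$ be the image of $M$ in $N$. The kernel of $M\to M_0$ is $A$-torsion, because $B/A$ is. If $M_0$ is good, then this kernel is finitely generated and hence good. So it suffices to treat $M_0$.

Filter $N$ by the $A\otimes C$-modules $M_{i+1}=M_i+Y'M_i$, and let $G=\bigoplus_{i\ge1}G_i$ with $G_i=M_i/M_{i-1}$. Then $G$ is a finitely generated module over $A/\fa\otimes\ol B\otimes C$, so it is good. If $M$ has a character, then $\ch M_0=\ch N-\ch G$ is D-finite. It remains to prove that $M_0$ is slow.

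Let $P$ be the sum of $Y$ and generators of $C$, and fix $p$. By Lemma~\ref{lem:hook}, applied to $\Kos(P;N)$ and $\Kos(P;G)$, the object $\rH_p(P;M_0)$ lies in an $(a|a)$-hook with $1\le a=o(p)$. We may therefore evaluate every variable on $\bC^{a|a}$. All rings are now noetherian, so each $\rH_j(P;M_0)$ has bounded degree. We must make the bound effective. Implied constants below are independent of $p$.

\emph{Step 1: cutting down $\ol B$.} Say $\ol B$ lies in the $(b|b)$-hook. Its part of degree $n$ has $e^{O(n)}$ irreducible summands, as one sees by evaluating on $\bC^{b|b}$. On $\bC^{a|a}$, each has dimension at most $\dim\Sym^n(\bC^{a|a}\otimes\bC^{b|b})\le2^{n+4ab}$. The even elements of $\ol B(\bC^{a|a})$ of degree divisible by eight thus form a standard graded commutative ring $R$ with $\dim R_a=e^{O(a)}$. So $\dim R_a<\binom{a+r}{r}$ for some $r=O(a)$.

By the Eakin--Sathaye theorem \cite{ES}, in the form \cite[Theorem~2.1]{Ca}, this inequality implies that $R_a=(\zeta_1,\ldots,\zeta_r)R_{a-1}$ for some $\zeta_i\in R_1$. Any product of $2a+1$ homogeneous generators has an even subproduct of $2a$ of them, so $(Y')^{2a+1}\subset(\zeta)$ in $\ol B$. Lift the $\zeta_i$ to $\Sym^2(Y')$.

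\emph{Step 2: bounds for $N$ and $G$.} Put $p_1=p+r+2$. Let $\tau=o(p^2)$ bound the degrees of $\rH_j(P\oplus Y';N)$ and $\rH_j(P\oplus Y';G)$ for $j\le p_1$. Let $X$ be $\Kos(P,\zeta;N)$ or $\Kos(P,\zeta;G)$, and let $h_j$ be the top degree of $\rH_j(X)$. This homology is killed by $(Y')^{2a+1}$. Its generators come from $\rH_j(Y';X)$ and from $\rH_{j-i+1}(Y';\rH_i(X))$ with $i<j$. Hence
\[
h_j\le8a+\max\big(\tau+8r,\ \max_{i<j}(h_i+4(j-i+1))\big).
\]
So for $j\le p_1$ we have
\[
h_j\le n_1:=\tau+8r+(8a+8)(p_1+1)=o(p^2).
\]
Also, $\rH_j(P;G)$ is a subquotient of $\Sym(Y')\otimes\rH_j(P\oplus Y';G)$. Thus $\rH_j(P;G_i)$ vanishes in degrees $>\tau+4i$ for $j\le p_1$. In these degrees, $\rH_j(P;M_i)=\rH_j(P;M_0)$ for $j<p_1$.

\emph{Step 3: the bound for $M_0$.} Suppose $\rH_p(P;M_0)$ is non-zero in a degree $n>n_1$. Consider
\[
X=\bigoplus_{i\ge0}\Kos(P;M_i)_{n+4i},
\]
on which each $\zeta_k$ acts, raising the index $i$ by two. By Step 2, $\rH_j(X)$ vanishes in large index for $j<p_1$, while $\rH_p(X)$ is non-zero in index zero. A class of top index in $\rH_{p+k}(\zeta_1,\ldots,\zeta_k;X)$ is killed by $\zeta_{k+1}$. So induction on $k$ shows that $\rH_{p+r}(\zeta;X)$ is non-zero in some index $i\ge2r$.

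This group is the degree $n+4i$ part of $\rH_{p+r}(X_i)$, where
\[
X_i=\bigoplus_k{\textstyle\bigwedge^k}(\zeta)\otimes\Kos(P;M_{i-2k})\subset\Kos(P,\zeta;N).
\]
For $i'>2r$, the quotient $X_{i'}/X_{i'-1}$ is a summand of $\Kos(P,\zeta;G)$. By Step 2, in degrees $>n_1$ we therefore have $\rH_{p+r}(X_i)=\rH_{p+r}(P,\zeta;N)=0$. This contradiction shows that $\rH_p(P;M_0)$ lies in degrees $\le n_1$.
\end{proof}

\subsection{Quartics of bounded strength}

A {\bf block} is an irreducible functor of $V$ whose degree and polynomial degree are both four. Let $\cL_0$ be the class of quotients of algebras
\[
\Sym(S_1)/\fa_1\otimes\cdots\otimes\Sym(S_k)/\fa_k\otimes C,
\]
where the $S_i$ are blocks, the $\fa_i$ are non-zero ideals, and $C\in\cK$.

\begin{proposition} \label{prop:weak}
Every algebra in $\cL_0$ is good.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:dev}, it suffices to show that a quotient domain $A$ of $\bigotimes\Sym(S_i)/\fa_i$ is $\cK$-good, given that its proper quotients are. By the same lemma, it suffices to treat a prepared quotient domain $R$ of $A\otimes C$. We may assume $A\subset R$.

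Each $S_i$ is weak at the faithful point $x$ of $R$, by Lemma~\ref{lem:strength}. Proposition~\ref{prop:param} gives $A\subset T=K\otimes\Sym(W)$, with the blocks mapping to $T_+^2$. Lemma~\ref{lem:alg} gives a finite rank quotient of $V\otimes A$, and hence of $V\otimes R$, such that the forms in $W_1$ vanish on $Q$. So $x|_Q$ is induced by a map $A\to T_2=K\otimes\Sym(W_2)$ and the point $w|_Q$. This point is faithful, since a bilinear form of infinite rank keeps infinite rank on a subspace of finite codimension.

Let $\fq$ be the kernel of $A\to\wt T_2$. Then $A/\fq$ is quadratic, with coefficient field $K(t)$. It is $\cK$-good, by assumption if $\fq\ne0$ and by Proposition~\ref{prop:quad} if $\fq=0$. The ideal $\fb$ generated by $\fq(Q)$ is $\fp$-stable and killed by $x$. Moreover, $\Sh_E(R)/\fb$ is a quotient of $A/\fq\otimes C'$ with $C'\in\cK$, because the new generators have degree $\le3$ in $Q$. Proposition~\ref{prop:kempf} applies.
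\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{thm:good}]
Let $\cL_m$ be the class of quotients of $\Sym(S_1\oplus\cdots\oplus S_m)\otimes C$, where the $S_i$ are blocks and $C\in\cL_0$. We show by induction on $m$ that these algebras are good.

Filter a module by powers of each block in turn. The associated graded module has the same character, and if it is slow then so is the original. So we may introduce a new undesignated weight for each block; setting the corresponding indeterminates to $1$ preserves D-finiteness. The blocks now have distinct weights $\nu_i$. By Lemma~\ref{lem:dev}, it suffices to treat a prepared domain $A$.

Suppose that $K\otimes\bigoplus S_i$ has no weak subfunctor at $x$. Apply Proposition~\ref{prop:param} to the frames and blocks of $C$, with $P'$ the sum of its blocks. This parametrizes $x|_C$ by generators of degree $\le3$. Together with the $S_i$, they give a faithful point. Replacing each $\bS_\lambda(V)$ among the $S_i$ by a new variable $V_\lambda$ gives an algebra in $\cL_0$. So $A$ is good by Proposition~\ref{prop:subst}.

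Otherwise, a non-zero combination $\sum c_jf_j$ is weak, where $f_1,\ldots,f_k\colon S\to A$ are the blocks of one shape and parity. By Lemma~\ref{lem:strength}, it kills a non-zero ideal $\fa\subset\Sym(S)$. Let $z_j$ be indeterminates of degree zero and weight $-\nu_j$. Let $A'$ be the quotient of $A[z]$ by the image of $\fa$ under $\sum z_jf_j$.

Given a finitely generated module $M$, let $X$ be the part of $z$-degree $n$ in the \v Cech complex of $M\otimes_AA'$ for the standard cover of $\mathbf{P}^{k-1}$. Its fiber at $x$ is $M_x$ tensored with the \v Cech complex of the graded ring $A'_x$. This ring has non-empty $\operatorname{Proj}$, since $z=c$ is a zero. For $n\gg0$, choose a set of monomials forming a basis of $(A'_x)_n$, and let $Z\ne0$ be their span. Then $M\otimes Z\to X$ has a cone with torsion cohomology.

On the chart $z_i\ne0$ we can replace the generator $f_i$ by $\sum(z_j/z_i)f_j$. After forgetting the undesignated weights, the chart thus lies in $\cL_{m-1}$. So the terms of $X$ are slow. In each degree, $X$ computes the cohomology of coherent sheaves on projective space over $A_0$. By Lemma~\ref{lem:compare}, $M$ is slow.

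Finally, let $A_0=\bC$. Let $\chi_i$ be the Euler characteristic of the Koszul complex of the elements $z_j/z_i$, $j\ne i$, acting on the module defined by $M\otimes_AA'$ on the $i$th chart. Its homology modules are finitely generated over $A/f_i(\fa)$, which lies in $\cL_{m-1}$. So $\chi_i$ is D-finite. The fixed point formula gives
\[
\sum_j(-1)^j\ch\rH^j(X)=\sum_{i=1}^k\frac{t^{-n\nu_i}\chi_i}{\prod_{j\ne i}(1-t^{\nu_i-\nu_j})}.
\]
Indeed, both sides are additive, and the formula is standard for free $\bC[z]$-modules. So the left side is D-finite. By Lemma~\ref{lem:compare}, so is $\ch M\cdot\ch Z$. Since $\ch Z$ is a non-zero Laurent polynomial, $M$ is D-finite.
\end{proof}

\section{Other cases} \label{s:other}

\subsection{Skew-commutative algebras and higher degrees}

We have allowed odd generators throughout, so Theorem~\ref{thm:good} includes exterior algebras on functors of degree $\le4$, with characters counted with signs. Theorem~\ref{thm:K} also covers algebras generated in arbitrarily high degrees. Examples are those whose partitions lie in a fixed hook, and the coordinate rings of tensors in $V^{\otimes6}$ of bounded rank as bilinear forms on $V^{\otimes3}$.

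\subsection{Orthogonal Schur functors}

Let $\mathcal{A}$ be the category of orthogonal Schur functors of \cite{SS3}. Its objects are the subquotients of sums of the functors $V^{\otimes n}$ on non-degenerate quadratic spaces and isometries. The noetherianity theorem of that paper is the case $P=0$ of the following statement.

\begin{corollary}
Let $P$ be a finite sum of functors $V^{\otimes n}$ with $1\le n\le4$. Every finitely generated $\Sym(P)$-module in $\mathcal{A}$ is noetherian.
\end{corollary}

\begin{proof}
It suffices to treat $M=\Sym(P)\otimes V^{\otimes m}$. An element $s$ of $\Sym(\Sym^2V)\otimes M(V)$ is an $M(V)$-valued polynomial function of a quadratic form on $V$. Given a submodule $N\subset M$, let $\wt N(V)$ consist of those $s$ such that $\phi(s(\phi^*\omega))\in N(V',\omega)$ for all non-degenerate $(V',\omega)$ and all linear maps $\phi\colon V\to V'$. This is a submodule of a finitely generated module over the good algebra $\Sym(\Sym^2\oplus P)$. So it suffices to show that $\wt N$ determines $N$.

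Let $v\in N(V,\omega)$. In any bounded range of degrees, the spaces $N(V,\omega')$ form a $\GL(V)$-equivariant vector bundle on the affine variety of non-degenerate forms $\omega'$. So there is a polynomial section $s$ through $v$ that is divisible by the discriminant. If $\dim V'<\dim V$, then $s(\phi^*\omega')=0$. Otherwise a general $\phi$ is an isometry from a non-degenerate space. Thus $s\in\wt N(V)$, and $N(V,\omega)$ is the set of values of $\wt N(V)$ at $\omega$.
\end{proof}

The same proof applies to symplectic Schur functors.

\subsection{Degree five}

Lemma~\ref{lem:model} depends on the fact that a general quartic built from quadrics determines its decomposition up to finitely many parameters. For a quintic $q_1c_1+q_2c_2$, the cubics can be replaced by $c_1+\ell q_2$ and $c_2-\ell q_1$ for any linear form $\ell$. The ambiguity is now infinite dimensional and depends on the quadrics, so none of our moves removes it. This is where the argument stops.

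\end{document}
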